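# Local times of Weierstrass functions and the Hausdorff measure of their graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every rational $b>1$ and every $0<H<1$, we prove that the Weierstrass function $\sum_{n\ge0}b^{-nH}\cos(2\pi b^nx)$ has a jointly Hölder continuous local time. Consequently its graph has positive and finite $(2-H)$-dimensional Hausdorff measure, and has Assouad dimension $2-H$. For these $b$, in particular for all integers $b\ge2$, this answers questions of Ren–Shen and of Fraser. The results extend to arbitrary phases, to real analytic generating functions, and to smoother perturbations.

## 1. Introduction

Let $b>1$ and $0<H<1$, let $\phi:\mathbb R\to\mathbb R$ be real analytic and $1$-periodic, and put
$$W(x)=\sum_{n\ge0}b^{-nH}\phi(b^nx+\theta_n).$$
The classical Weierstrass function has $\phi(x)=\cos2\pi x$ and $\theta_n=0$. The *occupation measure* of a function $F$ on an interval $I$ is the image under $F$ of Lebesgue measure on $I$. Its density, when it exists, is the *local time*.

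### Previous results

**Dimension and measure of the graph.** The classical graph has Hausdorff dimension $2-H$. For integer $b$ this is due to Barański, Bárány and Romanowska [BBR] in part of the parameter range, and to Shen [S] in general. Ren and Shen [RS] treated analytic $\phi$, and Li, Pan, Tong and Xu [LPTX] treated finitely smooth $\phi$. Real $b$ was settled by Iuzhakov for the cosine (see [L]) and by Liu [L] for analytic $\phi$.

The $(2-H)$-dimensional Hausdorff measure of the graph is finite. Ren and Shen asked whether it is zero, even for integer $b$, and suggested a link with boundedness of occupation densities [RS, Problem 2]. The dimension theorems do not decide this.

**Local times.** Geman and Horowitz [GH] posed the problem of deciding which deterministic Fourier series have local times. Absolute continuity of the occupation measure is known for randomized Weierstrass functions [Ro], for certain Takagi-type functions [IMP], and for a prevalent Lipschitz $\phi$ [BKM]. Related results for projections of self-affine measures are in [ARW]. None of these statements covers a given classical Weierstrass function.

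**Assouad dimension and level sets.** Fraser [F, Question 17.11.1] asked for the Assouad dimension of the classical graph. For integer $b$, Chrontsios-Garitsis [CG] proved that it is less than $2$, and that all level sets have Assouad dimension less than $1$. Lower bounds for graphs in terms of level sets are studied in [YSLL].

### New results

Call $\phi$ *reduced* if $\mathcal A=\{k\ge1:\hat\phi(k)\ne0\}$ is nonempty, has greatest common divisor $1$, and contains no two distinct elements with ratio in $b^{\mathbb Z}$. The cosine is reduced. Throughout, **$b>1$ is rational** and one of the following holds:

- **(A)** $\phi$ is reduced, and the phases $\theta_n$ are arbitrary;
- **(B)** all $\theta_n=0$, and $W$ is not real analytic.

Let $F=W+g$, where $g:[0,1]\to\mathbb R$ is $\beta$-Hölder for some $\beta\in(H,1]$. The main case is $g=0$.

**Theorem 1.** *There are $\alpha>0$ and $C<\infty$ such that, on every interval $I\subset[0,1]$, the function $F$ has a continuous local time $L_I$ satisfying*
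$$L_I(y)\le C|I|^{1-H},\qquad |L_I(y)-L_I(y')|\le C|I|^{1-H}\Big(\frac{|y-y'|}{|I|^H}\Big)^{\alpha}\tag{1}$$
*for all $y,y'$. The constants depend only on $b,H,\phi,\beta$ and a bound for the Hölder seminorm of $g$. In particular, $(y,t)\mapsto L_{[0,t]}(y)$ is jointly Hölder continuous.*

**Theorem 2.**

1. *The graph of $F$ over $[0,1]$ has positive and finite $\mathcal H^{2-H}$ measure.*
2. *Its Assouad dimension is $2-H$.*
3. *For every $y$, we have $\mathcal H^{1-H}(F^{-1}(y))\le C$ and $\dim_A F^{-1}(y)\le1-H$.*
4. *For every $y\in F([0,1])$ outside a compact set of Hausdorff dimension less than $1$, we have $\mathcal H^{1-H}(F^{-1}(y))>0$.*

We do not treat irrational $b$, and we do not optimize $\alpha$.

Analyticity cannot be weakened to $C^\infty$ in (B). Take $b=3$, $H=1/2$, and a smooth $\phi\ge0$ vanishing exactly on the middle-thirds Cantor set modulo $1$. Then $W$ vanishes on a set of dimension greater than $1-H$. It is not Lipschitz, since $W(3^{-n}/2)\ge3^{-n/2}\phi(1/2)$.

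### Method

As in the work of Romito and Tolomeo [RT], the regularity of an occupation measure can be read from *cancellation between the masses of concentric small balls*. They obtain this cancellation for random paths from the laws of the increments. We obtain it deterministically and make it self-improving.

Let $d\ge1-H$ be the worst growth exponent of approximate level sets. We show that the difference of normalized masses at radii $s$ and $s/2$ is smaller, by a power of $s$, than the bound that $d$ gives for each mass. Summing over radii forces $d=1-H$. The same estimate then gives a Hölder density.

The cancellation comes from pieces of the graph that are almost translates of one another but have slightly different slopes. To exploit it we adapt Dolgopyat's method in the form given by Dyatlov and Jin [DJ]. The use of analytic differences between pieces follows [RS]. Perturbations are handled by a localized version of the telescoping argument in [RT, Proposition 3.3]. The proofs use none of the dimension theorems above.

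Constants $C,c>0$ and implied constants depend only on $b,H,\phi$ and on any displayed subscripts. In Sections 6 and 7 they may also depend on $\beta$ and the seminorm of $g$. We write $\mathrm i=\sqrt{-1}$ and $\|f\|_J=\sup_J|f|$.

## 2. Preliminaries

Write $b=p/q$ in lowest terms and put $\gamma=b^{H-1}<1$. For $\theta\in\mathbb R^{\mathbb Z}$ define
$$\Gamma(x)=\sum_{j\ge1}b^{jH}\big(\phi(b^{-j}x+\theta_{-j})-\phi(\theta_{-j})\big),\qquad V=W+\Gamma .$$
The function $\Gamma$ is real analytic, and Lipschitz uniformly in $\theta$.

### Reduction of (B) to (A)

This reduction is from [KMY] and [L, Proposition 2.3]. Take all phases zero. Let $\mathcal Q$ be the set of positive integers $k$ that are minimal in $kb^{\mathbb Z}\cap\mathbb N$, and put
$$c_k=\sum_{j\ge0:\ kb^j\in\mathbb N}b^{jH}\hat\phi(kb^j),\qquad \psi(x)=2\operatorname{Re}\sum_{k\in\mathcal Q}c_ke^{2\pi\mathrm ikx}.$$
Since $|c_k|\le\sum_{l\ge k}l|\hat\phi(l)|$, the function $\psi$ is real analytic. The series
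$$V(x)-V(0)=\sum_{n\in\mathbb Z}\sum_{k\ne0}b^{-nH}\hat\phi(k)(e^{2\pi\mathrm ikb^nx}-1)$$
converges absolutely. Regrouping shows that it is unchanged when $\phi$ is replaced by $\psi$.

If $\psi=0$, then $W$ is real analytic. Otherwise $\psi(x)=\phi_0(k_0x)$ with $\phi_0$ reduced and $k_0\in\mathbb N$. Then $W(x)-W^{\phi_0}(k_0x)$ is Lipschitz, where $W^{\phi_0}$ is generated by $\phi_0$. So Theorem 1 in case (B) follows from case (A), after changing variables and cutting each interval into $k_0$ equal parts. **From now on $\phi$ is reduced.**

### The exponent $d$

Let $\mathcal V$ be the family of all functions $V+\text{constant}$, as $\theta$ ranges over $\mathbb R^{\mathbb Z}$. It is invariant under translations of $x$ and under $V\mapsto b^{jH}V(b^{-j}\,\cdot)$ for $j\in\mathbb Z$. Its members satisfy
$$|V(x)-V(x')|\le C\sum_{n\in\mathbb Z}b^{-nH}\min(1,b^n|x-x'|)\le C|x-x'|^H.\tag{2}$$

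Given $V\in\mathcal V$ and $y\in\mathbb R$, call an interval $I$ *active* if $\inf_I|V-y|\le|I|^H$. An interval containing an active interval is active.

Let $N_n$ be the maximum, over all $V$, $y$ and $I$, of the number of active intervals among the $p^n$ equal parts of $I$. Then $N_{n+m}\le N_nN_m$. Hence $d=\lim n^{-1}\log_pN_n\le 1$ exists, and
$$p^{dn}\le N_n\le C_\varepsilon p^{(d+\varepsilon)n}\qquad(\varepsilon>0).\tag{3}$$
By (2), the $p^n$ values $V(jp^{-n})$, $0\le j<p^n$, lie in an interval of length $C$. The pigeonhole principle gives $N_n\ge cp^{(1-H)n}$, so
$$d\ge1-H>0 .$$

### Differences between pieces

Let $\mathcal D_m$ be the family of intervals $[a,a+p^m)$ with $a\in p^m\mathbb Z$. For $m\ge0$ and $I,I'\in\mathcal D_m$ with left endpoints $a,a'$, put
$$h_{I,I'}(x)=\Gamma(a+p^mx)-\Gamma(a'+p^mx)\quad(0\le x\le1),\qquad \delta(I,I')=\|h_{I,I'}'\|_{[0,1]}.$$
Then $\delta$ is a pseudometric on $\mathcal D_m$. If $p^j\mid a-a'$, the first $j$ terms of $\Gamma$ cancel in this difference. Thus
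$$\delta(I,I')\le Cp^m\gamma^j\qquad\text{if }p^j\mid a-a'.\tag{4}$$

**Lemma 3.** *There is an integer $Q\ge1$, independent of $\theta$ and $m$, with the following property. If $I\ne I'$ and $\delta=\delta(I,I')\le p^{-Q}$, then $h=h_{I,I'}$ satisfies:*

1. *$\|h''\|_{[0,1]}\le C\delta$.*
2. *For $0<\varepsilon<1$, the set $\{|h'|\le\varepsilon\delta\}$ is covered by $Q$ intervals of length $C\varepsilon^{1/Q}$.*
3. *$a\equiv a'\pmod{p^{m+1}}$, and the parents $\hat I,\hat I'\in\mathcal D_{m+1}$ satisfy $\delta(\hat I,\hat I')\le\frac12p^Q\delta$.*

*Proof.* Let $\mathcal K$ consist of the functions
$$f(z)=\sum_{l\ge1}\gamma^l\big(\phi'(b^{-l}z+\alpha_l)-\phi'(b^{-l}z+\alpha'_l)\big),$$
where $\alpha_l,\alpha_l'\in\mathbb R/\mathbb Z$ and $\alpha_1-\alpha_1'\in\{1/p,\dots,(p-1)/p\}$. These functions are holomorphic on a fixed strip around $\mathbb R$, and $\mathcal K$ is compact for uniform convergence there.

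No member of $\mathcal K$ vanishes identically. Indeed, $f$ is an absolutely convergent trigonometric series with the distinct frequencies $\pm kb^{-l}$, $k\in\mathcal A$. Its coefficient at $k/b$ vanishes only if $k(\alpha_1-\alpha_1')\in\mathbb Z$. This cannot hold for all $k\in\mathcal A$, since $\gcd\mathcal A=1$.

Next, there is $Q_0\ge1$ such that each $f\in\mathcal K$ factors on $[-1,1]$ as $f=PE$, where $P$ is a monic complex polynomial of degree at most $Q_0$, and
$$C^{-1}\le|E|\le C,\qquad |E'|\le C .$$
To see this near a given $f_0\in\mathcal K$, choose a rectangle around $[-1,1]$ in the strip with no zero of $f_0$ on its boundary. By Rouché's theorem, all nearby $f$ have the same number of zeros inside, and these stay away from the boundary. Let $P$ have exactly these zeros. The maximum principle for $E$ and $1/E$, and Cauchy's estimate, give the bounds. Compactness makes them uniform.

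Let $J\subset\hat J\subset[-1,1]$ be intervals with $|\hat J|=p|J|$. Equivalence of norms on polynomials of degree at most $Q_0$ gives
$$|J|\,\|f'\|_J\le C\|f\|_J,\qquad\|f\|_{\hat J}\le C\|f\|_J.\tag{5}$$
Suppose $x\in J$ is at distance at least $t|J|$ from every root $z$ of $P$, where $0<t\le1$. Then $|x'-z|\le(2/t)|x-z|$ for all $x'\in J$, so
$$|f(x)|\ge c\,t^{Q_0}\|f\|_J.\tag{6}$$

Now let $j\ge m$ be maximal with $p^j\mid a-a'$. Since $\gcd(p,q)=1$, we have $(a-a')b^{-j-1}\in p^{-1}\mathbb Z\setminus\mathbb Z$. Therefore, with $J=[0,p^mb^{-j}]$ and some $f\in\mathcal K$,
$$h'(x)=p^m\gamma^jf(|J|x),\qquad\delta=b^{jH}|J|\,\|f\|_J .$$
If $|J|\ge1/p$, compactness gives $\delta\ge p^{-1}\|f\|_{[0,1/p]}\ge c$. So for large $Q$ the hypothesis forces $|J|<1/p$. Then $p^{m+1}<b^j\le p^j$, and hence $j>m$.

The parents therefore differ by the same translation $a-a'$. Thus $\delta(\hat I,\hat I')=p^{m+1}\gamma^j\|f\|_{\hat J}$ for an interval $\hat J$ as in (5). All three assertions follow from (5) and (6) when $Q\ge Q_0$ is large. ∎

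Finally, fix $j_0\in\mathbb N$ with $b^{-j_0H}\le p^{-3}$, and put $T=q^{j_0}$. If $t\in T^n\mathbb Z$, then $b^lt\in\mathbb Z$ for $0\le l\le j_0n$. Hence
$$\|W(\cdot+t)-W\|_{\mathbb R}\le Cp^{-3n}\qquad(t\in T^n\mathbb Z).\tag{7}$$
For integer $b$, we have $T=1$ and the left side is zero.

## 3. Large values of exponential sums

The next lemma says that an exponential sum with many separated frequencies can be nearly maximal only on a set that branches very little at many scales. The induction on scales, and the norm used in it, are adapted from [DJ].

**Lemma 4.** *Let $C_0=e^{16}$. For every integer $B\ge4$ there is $\tau\in(0,1)$ with the following property. Let $u\ge1$, and let $\omega_1,\dots,\omega_M$ be $1$-separated points in a half-open interval of length $B^{u-1}$. Put $\Psi(t)=\sum_ic_ie^{\mathrm i\omega_it}$, where $|c_i|=1$.*

*In the tree of $B$-adic subintervals of $[0,1)$, one can mark at most two children of each vertex so that every interval $U$ of generation $u$ satisfies*
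$$\|\Psi\|_U\le M\big(C_0^uB^{\nu(U)}/M\big)^\tau ,$$
*where $\nu(U)$ is the number of marked intervals containing $U$.*

*Proof.* We may assume $\omega_i\in[0,B^{u-1})$. Define $\sigma>0$ by $B^\sigma(1-\frac12B^{-8})=1$, and put $\tau=\sigma/(1+\sigma)$. For a $B$-adic interval $\Omega$ of frequencies, put
$$\Psi_\Omega(t)=\sum_{\omega_i\in\Omega}c_ie^{\mathrm i(\omega_i-\min\Omega)t}.$$
For $B$-adic intervals with $|U|=B^{-j}$ and $|\Omega|=B^{j-1}$, where $0\le j\le u$, define
$$m(U,\Omega)=\max\Big\{\|\Psi_\Omega\|_U,\frac{\|\Psi_\Omega'\|_U}{4|\Omega|}\Big\},\qquad Z(U)=\sum_{|\Omega|=B^{j-1}}m(U,\Omega)^{1+\sigma}.$$
Separation gives $Z([0,1))=M$. In generation $u$ we have $Z(U)\ge\|\Psi\|_U^{1+\sigma}$.

Fix $U$ of generation $j<u$ and $\Omega$ of length $B^j=1/|U|$. Let $\Omega_0,\dots,\Omega_{B-1}$ be the children of $\Omega$, in order. Put $m_l=m(U,\Omega_l)$ and $\Sigma=\sum_lm_l$. Then
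$$\Psi_\Omega=\sum_lz_l,\qquad z_l(t)=e^{\mathrm il|\Omega|t/B}\Psi_{\Omega_l}(t).$$
On $U$ we have $|\Psi_\Omega|\le\Sigma$ and $|\Psi_\Omega'|\le(1+4/B)|\Omega|\Sigma\le2|\Omega|\Sigma$. So for every child $U'$ of $U$,
$$m(U',\Omega)\le\max\{\|\Psi_\Omega\|_{U'},\Sigma/2\}\le\Sigma,\qquad\text{and}\qquad\Sigma^{1+\sigma}\le B^\sigma\sum_lm_l^{1+\sigma}\tag{8}$$
by Hölder's inequality. We claim that distinct non-adjacent children $U',U''$ satisfy
$$\tfrac12\big(m(U',\Omega)^{1+\sigma}+m(U'',\Omega)^{1+\sigma}\big)\le C_0^\sigma\sum_lm_l^{1+\sigma}.\tag{9}$$
Assume $\Sigma>0$, put $\pi_l=m_l/\Sigma$, and call $l$ *heavy* if $\pi_l\ge B^{-2}$.

*Case 1: at most $40$ indices are heavy.* Since $x\log(1/x)\le\min(1/e,\sqrt x)$, we have
$$\sum_l\pi_l\log(1/\pi_l)\le40/e+1\le16 .$$
Jensen's inequality gives $\sum\pi_l^{1+\sigma}\ge e^{-16\sigma}$. Together with (8), this proves (9).

*Case 2: more than $40$ indices are heavy.* Choose heavy $l,l'$ with $l'-l\ge40$. Suppose that $|\Psi_\Omega|>(1-B^{-8})\Sigma$ at some $t'\in U'$ and also at some $t''\in U''$. At both points,
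$$|z_l+z_{l'}|\ge m_l+m_{l'}-B^{-8}\Sigma .$$
Put $\zeta=z_{l'}\overline{z_l}/(m_lm_{l'})$, so that $|\zeta|\le1$ on $U$. Squaring gives $1-\operatorname{Re}\zeta\le B^{-8}\Sigma^2/(m_lm_{l'})\le B^{-4}$. Hence
$$|1-\zeta(t')|\le2B^{-2},\qquad|1-\zeta(t'')|\le2B^{-2}.\tag{10}$$

Write $\zeta(t)=e^{\mathrm i\omega t}v(t)$ with $\omega=(l'-l)|\Omega|/B$. On $U$ we have $|v'|\le8|\Omega|/B\le\omega/5$, and (10) gives $|v(t')|\ge1/2$. The number $\Delta=\omega|t'-t''|$ lies in $[40B^{-2},1]$. Therefore
$$|\zeta(t')-\zeta(t'')|\ge\tfrac12|e^{\mathrm i\Delta}-1|-\Delta/5\ge\Delta/5\ge8B^{-2},$$
which contradicts (10).

So one of $m(U',\Omega)$, $m(U'',\Omega)$ is at most $(1-B^{-8})\Sigma$. The left side of (9) is then at most $(1-\frac12B^{-8})\Sigma^{1+\sigma}$. By (8) and the choice of $\sigma$, this is at most $\sum m_l^{1+\sigma}$. This proves (9).

Mark a child $U'$ of $U$ if $Z(U')>C_0^\sigma Z(U)$. Summing (9) over $\Omega$ shows that any two marked children are adjacent, so there are at most two. By (8), every child satisfies $Z(U')\le B^\sigma Z(U)$. In generation $u$ we therefore have $Z(U)\le M(C_0^uB^{\nu(U)})^\sigma$, which gives the lemma. ∎

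## 4. An oscillatory estimate near a level set

Let $\mathcal X_k$ be the set of smooth real functions $\chi$ supported in $[-2^{-k},2^{-k}]$ with $|\chi^{(j)}|\le1$ for $0\le j\le k$. This section proves the following estimate.

**Proposition 5.** *There are $K\in\mathbb N$ and $\eta\in(0,1)$ such that*
$$\Big|\int_I\chi(V(x)-y)e^{\mathrm i\xi V(x)}\,dx\Big|\le C_\varepsilon(1+|\xi|)^{-3}|I|^{d+\varepsilon}$$
*for all $V\in\mathcal V$, $y\in\mathbb R$, $\chi\in\mathcal X_K$, $\varepsilon>0$, intervals $I$ with $|I|\ge1$, and $|\xi|\le|I|^\eta$.*

Fix $V=W+\Gamma$ and $y$; an additive constant in $V$ can be absorbed into $y$. Fix a real number $R$ and an integer $n$ with $p^{6Q}\le R\le p^n$. Define the integer $w\ge1$ by $p^{6Qw}\le R<p^{6Q(w+1)}$, and put
$$\rho=p^{-Qw},\qquad r=\rho^{-5}/R,\qquad M=\lceil p^{dw/4}\rceil\ge2.$$
Then
$$p^{-n}\le r\le\rho\le p^{-Q},\qquad \rho\le CR^{-1/6},\qquad6Qw\le n .$$

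A *cluster of level $m\ge3n$* is a family of $M$ active intervals $I_1,\dots,I_M\in\mathcal D_m$ whose left endpoints are congruent modulo $T^n$, and which satisfy
$$\|h_{I_i,I_j}\|_{[0,1]}\le2r,\qquad\rho r\le\delta(I_i,I_j)\le r\qquad(i\ne j).$$
We show first that clusters cover almost all of an approximate level set, and then that each cluster produces cancellation.

### Covering by clusters

**Lemma 6.** *There is a constant $C_1$ with the following property. For every $n'\ge3n$ there is a family of clusters whose members, taken all together, are pairwise disjoint subintervals of $[0,p^{n'})$. These members cover*
$$\{x\in[0,p^{n'}):|V(x)-y|\le1\}$$
*up to a set of measure at most $p^{C_1n+dn'/4}$.*

*Proof.* Process the levels $m\in\{3n,3n+w,3n+2w,\dots\}$ with $m\le n'$ in decreasing order. At level $m$, start with the active intervals of $\mathcal D_m$ in $[0,p^{n'})$ that are not contained in a member of a cluster already selected. Select and remove clusters until the remaining family $\mathcal R_m$ contains none.

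The uncovered part of the set lies in the intervals of $\mathcal R_{3n}$. Let $E$ be the set of their left endpoints. It suffices to prove $\#E\le p^{O(n)+dn'/4}$.

For $a\in E$, let $I_m(a)\in\mathcal D_m$ be the interval containing $a$. At each processed level, $I_m(a)\in\mathcal R_m$. Call $E'\subset E$ *$m$-tight* if all $a,a'\in E'$ are congruent modulo $p^m$ and modulo $T^n$, and satisfy
$$|\Gamma(a)-\Gamma(a')|\le r,\qquad\delta(I_m(a),I_m(a'))\le r .$$

By (2) and the boundedness of $W$, we have $|\Gamma(a)-y|\le Cp^{3n}$ on $E$. Choose $j=O(n)$ so that the bound in (4), with $m=3n$, is at most $p^{-n}$. Sort $E$ by the value of $\Gamma$ to precision $r$, and by residues modulo $p^j$ and $T^n$. This partitions $E$ into $p^{O(n)}$ sets that are $3n$-tight.

Now let $E'$ be $m$-tight at a processed level $m$, and let $a,a'\in E'$. These points have the same relative position in $I_m(a)$ and $I_m(a')$. At that position, $h_{I_m(a),I_m(a')}$ equals $\Gamma(a)-\Gamma(a')$. Hence its supremum norm is at most $2r$.

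Since $\mathcal R_m$ contains no cluster, a maximal $\rho r$-separated subfamily of $\{I_m(a):a\in E'\}$ has at most $M-1$ members. So $E'$ splits into at most $M-1$ parts whose intervals have $\delta$-diameter at most $2\rho r$. We have
$$(p^Q/2)^w\cdot2\rho r\le r\le p^{-Q}.$$
Thus Lemma 3(3) can be applied $w$ times, and each part is $(m+w)$-tight.

After at most $(n'-3n)/w+1\le n'/w$ rounds we reach a level $m>n'$. At that level, tight sets have at most one element, by the congruence modulo $p^m$. Hence
$$\#E\le p^{O(n)}(M-1)^{n'/w}\le p^{O(n)+dn'/4}.\qquad∎$$

### Cancellation in a cluster

Given a cluster $I_1,\dots,I_M$ of level $m$, put
$$h_i=h_{I_i,I_1},\qquad\Phi(x)=\sum_{i=1}^Me^{\mathrm iRh_i(x)}.$$
For an interval $J\subset I_1$, let $x_J\in[0,1)$ be the relative position of its left endpoint in $I_1$. Let $\mathcal J$ be the family of active $J\in\mathcal D_n$ contained in $I_1$.

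**Lemma 7.** *There is $c_0\in(0,1/6]$, depending only on $b,H,\phi$, such that for every $\varepsilon>0$,*
$$\sum_{J\in\mathcal J}|\Phi(x_J)|\le C_\varepsilon MR^{-c_0}p^{(d+\varepsilon)(m-n)}.$$

*Proof.* Put $\lambda=d/(12Q)$. Since $d>0$ and $N_\ell=p^{(d+o(1))\ell}$, we can fix $B=p^\ell\ge4$ such that
$$C_0\le B^{\lambda/4},\qquad4N_\ell^{1-\lambda/2}\le B^{d(1-\lambda/4)}.\tag{11}$$
Let $\tau$ be given by Lemma 4. For bounded $w$ the assertion follows from (3), so assume that $w$ is large.

Cut $I_1$ into intervals $U$ of relative length $\rho^3=p^{-3Qw}$. Call $U$ *exceptional* if $|h_i'(x_U)-h_j'(x_U)|<\rho^2r$ for some $i\ne j$.

Apply Lemma 3(2), with parameter $\rho$, to $h_i-h_j=h_{I_i,I_j}$. It shows that the exceptional intervals lie in at most $CM^2$ intervals of $\mathcal D_{m-w}$. Their contribution to the sum is at most
$$M\cdot CM^2N_{m-w-n}\le C_\varepsilon Mp^{-dw/2}p^{(d+\varepsilon)(m-n)}.\tag{12}$$

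Let $U$ be active and not exceptional. By Lemma 3(1) and the identity $Rr\rho^6=\rho$, for $0\le t\le1$ we have
$$\Phi(x_U+\rho^3t)=\Psi(t)+O(M\rho),$$
where
$$\Psi(t)=\sum_ie^{\mathrm iRh_i(x_U)}e^{\mathrm i\omega_it},\qquad\omega_i=R\rho^3h_i'(x_U).$$
The $\omega_i$ are $1$-separated because $Rr\rho^5=1$, and $|\omega_i|\le\rho^{-2}$.

Put $u=\lfloor3Qw/\ell\rfloor$. Then $M\ge B^{\lambda u}$, and $B^{u-1}>2\rho^{-2}$ for large $w$. Identify $U$ with $[0,1)$ and apply Lemma 4. Consider the active subintervals $U'$ of generation $u$. There are at most $N_{\ell u}$ of them.

If $\nu(U')\le\lambda u/2$, then (11) gives $\|\Psi\|_{U'}\le MB^{-\tau\lambda u/4}$.

To count the other active $U'$, first choose the set of generations at which the interval containing $U'$ is marked. There are at most $2$ choices of child at each such generation, and at most $N_\ell$ at every other generation. So their number is at most
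$$2^u\,2^uN_\ell^{(1-\lambda/2)u}\le B^{du}B^{-d\lambda u/4}\le N_{\ell u}B^{-d\lambda u/4}.$$
On these intervals we use $|\Psi|\le M$. Altogether,
$$\sum_{U'\text{ active}}\big(\|\Psi\|_{U'}+CM\rho\big)\le CMN_{\ell u}\,p^{-cw}.$$

There are at most $N_{3Qw}$ active intervals $U$. Each $U'$ contains at most $N_{m-n-3Qw-\ell u}$ members of $\mathcal J$; this index is nonnegative because $m-n\ge6Qw$. By (3), the non-exceptional intervals contribute at most $C_\varepsilon Mp^{-cw}p^{(d+\varepsilon)(m-n)}$. Combining this with (12) and $R<p^{6Q(w+1)}$ proves the lemma. ∎

### Iteration

For fixed $R$ write
$$S_\chi(I)=\int_I\chi(V-y)e^{\mathrm iRV}dx,\qquad A_k(n)=1+\sup|S_\chi(I)|.$$
The supremum is over $V\in\mathcal V$, $y\in\mathbb R$, $\chi\in\mathcal X_k$ and all intervals $I$ of length $p^n$.

**Lemma 8.** *There is an integer $C_2\ge3$, and for each $k\ge0$ there is a number $R_k$, such that*
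$$A_{k+1}(n')\le C_\varepsilon R^{-c_0}p^{(d+\varepsilon)(n'-n)}A_k(n)$$
*whenever $\varepsilon>0$, $R_k\le R\le p^n$ and $n'\ge C_2n$.*

*Proof.* By translation invariance of $\mathcal V$, it suffices to estimate $S_\chi([0,p^{n'}))$ for $\chi\in\mathcal X_{k+1}$. Apply Lemma 6, and consider one of its clusters, of level $m$. Write $I_i=I_1+t_i$.

Let $J\in\mathcal D_n$ be contained in $I_1$, and put $v_i=h_i(x_J)$, so that $|v_i|\le2r$. By (7), for $x\in J$,
$$V(x+t_i)-V(x)=v_i+O(rp^{n-m}+p^{-3n})=v_i+O(rp^{-2n}).\tag{13}$$
Choose $R_k\ge p^{6Q}$ so large that $2r\le2^{-k-1}$ and the expression in (13) has modulus less than $1/2$.

If $J$ is not active, then $|V-y|>1/2$ on $J+t_i$. Hence $S_\chi(J+t_i)=0$.

Suppose $J$ is active. The function $z\mapsto\chi(z-y)e^{\mathrm iRz}$ is $2R$-Lipschitz, and $R|J|\le p^{2n}$. So (13) gives
$$S_\chi(J+t_i)=e^{\mathrm iRv_i}S_{\chi(\cdot+v_i)}(J)+O(r).$$
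If $v_i\ne0$, the function $(\chi(\cdot+v_i)-\chi)/v_i$ belongs to $\mathcal X_k$. Therefore
$$S_\chi(J+t_i)=e^{\mathrm iRv_i}S_\chi(J)+O(rA_k(n)).$$
Sum over $i$ and $J$. Using $\mathcal X_{k+1}\subset\mathcal X_k$, Lemma 7 and $r\le CR^{-1/6}$, we obtain
$$\Big|\sum_iS_\chi(I_i)\Big|\le A_k(n)\sum_{J\in\mathcal J}\big(|\Phi(x_J)|+CMr\big)\le C_\varepsilon MR^{-c_0}p^{(d+\varepsilon)(m-n)}A_k(n).$$

There are at most $N_{n'-m}/M$ selected clusters of level $m$, and at most $n'$ levels. Adding the uncovered set gives
$$A_{k+1}(n')\le C_\varepsilon n'R^{-c_0}p^{(d+\varepsilon)(n'-n)}A_k(n)+1+p^{C_1n+dn'/4}.$$
The factor $n'$ is absorbed by applying this with $\varepsilon/2$. If $C_2\ge2(C_1+2)/d$, the last two terms sum to at most $2p^{-n}p^{d(n'-n)}$. They are absorbed as well, because $p^{-n}\le R^{-c_0}$ and $A_k(n)\ge1$. ∎

*Proof of Proposition 5.* Counting active unit intervals gives the trivial bound
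$$|S_\chi(I)|\le C_\varepsilon|I|^{d+\varepsilon}\qquad(|I|\ge1,\ \chi\in\mathcal X_0).\tag{14}$$
This handles bounded $\xi$. By conjugation we may assume that $\xi=R$ is large and positive.

Put $K=\lceil3/c_0\rceil$ and $n_0=\lceil\log_pR\rceil\le2\log_pR$. Given $m\ge C_2^Kn_0$, apply Lemma 8 successively along the sequence
$$n_0,\ C_2n_0,\ \dots,\ C_2^{K-1}n_0,\ m,$$
starting from (14). This gives
$$A_K(m)\le C_\varepsilon R^{-3}p^{(d+\varepsilon)m}\qquad\text{whenever }R\le p^{m/(2C_2^K)}.\tag{15}$$

Let $\eta=\min\{1/(4C_2^K),\,d/6\}$ and suppose $R\le|I|^\eta$. Using the base-$p$ expansion of $|I|$, cut $I$ into fewer than $p$ intervals of each length $p^m\in[1,|I|]$, and one interval of length less than $1$.

Apply (15) to the pieces of length at least $|I|^{1/2}$. By (14), the other pieces contribute at most $C_\varepsilon|I|^{(d+\varepsilon)/2}\le C_\varepsilon R^{-3}|I|^{d+\varepsilon}$. Summing proves the proposition. ∎

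## 5. The small-ball estimate

**Proposition 9.** *We have $d=1-H$. There is $\kappa\in(0,1)$ such that every $V\in\mathcal V$ has, on every bounded interval $I$, a continuous local time $L^V_I$ satisfying (1) with $\alpha=\kappa$.*

*Proof.* By scaling we may assume $1\le|I|\le b$. Let $\mu$ be the occupation measure of $V$ on $I$.

Fix a Schwartz function $\varphi\ge0$ with integral $1$ and positive on $[-1,1]$, such that $\hat\varphi(\xi)=\int\varphi(z)e^{-\mathrm i\xi z}dz$ is supported in $[-\frac12,\frac12]$. Put $\varphi_s(z)=s^{-1}\varphi(z/s)$ and
$$G_s(y)=\int_I\varphi_s(V(x)-y)\,dx.$$
This is a smoothed, normalized small-ball mass, and
$$\mu([y-s,y+s])\le CsG_s(y).\tag{16}$$
As in [RT], we estimate the difference between consecutive radii. Put
$$d_*=d-(1-H)\ge0,\qquad\kappa=\frac{\eta/2-d_*}{H+\eta}.$$
At this stage we do not know the sign of $\kappa$.

**Step 1. For $0<s\le1$,**
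$$\|G_s-G_{s/2}\|_{\mathbb R}\le Cs^\kappa.\tag{17}$$

Let $X$ be the least power of $b$ with $X\ge s^{-1/(H+\eta)}$, and put $R=1/(sX^H)$. Then $cX^\eta\le R\le X^\eta$. With $\tilde V=X^HV(\cdot/X)\in\mathcal V$ and $\tilde y=X^Hy$, we have
$$G_s(y)-G_{s/2}(y)=X^{H-1}\int_{XI}\psi(\tilde V-\tilde y)\,dx,\qquad\psi=\varphi_{1/R}-\varphi_{1/(2R)}.$$
The transform $\hat\psi$ is supported in $[-R,R]$ and satisfies $|\hat\psi(\xi)|\le C|\xi|/R$.

Let $\chi$ be a fixed multiple of a member of $\mathcal X_K$, with $\chi=1$ near $0$. Rapid decay of $\varphi$ gives $|(1-\chi)\psi|\le CX^{-2}$. So this part of $\psi$ contributes $O(X^{-1})$ to the integral. For the other part, Fourier inversion of $\psi$ and Proposition 5 with $\varepsilon=\eta/2$ give
$$\Big|\int_{XI}(\chi\psi)(\tilde V-\tilde y)\,dx\Big|\le CX^{d+\eta/2}\int_{-R}^R\frac{|\xi|}{R}(1+|\xi|)^{-3}d\xi\le CX^{d-\eta/2}.$$
Thus $|G_s-G_{s/2}|\le CX^{d_*-\eta/2}$, which is (17).

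**Step 2. $d_*=0$.**

Suppose $d_*>0$. We have $G_1\le C$ and $\kappa\ge-d_*/(H+\eta)$. Summing (17) over dyadic radii and using (16) gives
$$\mu([y-s,y+s])\le Cs^{1-d_*/(H+\eta)}\qquad(0<s\le1),$$
uniformly in $V$, $I$ and $y$.

By scaling, $N_n$ is attained on an interval $I$ with $1\le|I|\le b$. On each of its active parts, (2) gives $|V-y|\le Cp^{-nH}$. Hence, for large $n$,
$$p^{(d-1)n}\le N_np^{-n}\le Cp^{-nH(1-d_*/(H+\eta))}.$$
Letting $n\to\infty$ yields $d_*\le d_*H/(H+\eta)$, a contradiction.

**Step 3. The density.**

Now $\kappa=\eta/(2H+2\eta)\in(0,1)$. By (17), the functions $G_{2^{-j}}$ converge uniformly to a bounded continuous function, which is the density of $\mu$.

The function $G_s-G_{s/2}$ has Fourier support in $[-1/s,1/s]$. By Bernstein's inequality its derivative is $O(s^{\kappa-1})$. Also $G_1'$ is bounded, and
$$\sum_{s=1,\frac12,\frac14,\dots}\min\big(s^\kappa,s^{\kappa-1}|y-y'|\big)\le C|y-y'|^\kappa .$$
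So the density is $\kappa$-Hölder with a uniform constant. Scaling gives (1) on every interval. ∎

## 6. Proof of Theorem 1

We have $F=V+(g-\Gamma)$ with $\Gamma$ Lipschitz. It therefore suffices to treat $V+g$, where $V\in\mathcal V$ and $g$ is $\beta$-Hölder on an interval $I$ of length at most $1$.

Rescale by a power $X\ge1$ of $b$ so that $1\le|I|\le b$. This multiplies the Hölder seminorm of $g$ by $X^{H-\beta}\le1$. It remains to find a uniformly bounded, uniformly Hölder local time in this normalization.

Let $\mathcal P_n$ be the partition of $I$ into $2^n$ equal intervals. Let $g_n$ equal $g(a_J)$ on each $J\in\mathcal P_n$, where $a_J$ is the left endpoint of $J$. The local time of $V+g_n$ on $I$ is the continuous function
$$u_n(y)=\sum_{J\in\mathcal P_n}L_J^V\big(y-g(a_J)\big).$$
Writing $\hat J\in\mathcal P_n$ for the parent of $J\in\mathcal P_{n+1}$, we have
$$u_{n+1}(y)-u_n(y)=\sum_{J\in\mathcal P_{n+1}}\Big(L_J^V\big(y-g(a_J)\big)-L_J^V\big(y-g(a_{\hat J})\big)\Big).$$

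By Proposition 9, each term has modulus at most $C2^{-n(1-H)}2^{-n\kappa(\beta-H)}$. If a term is nonzero, then $|V+g_n-y|\le C2^{-nH}$ throughout $J$. The set where this inequality holds has measure at most $C2^{-nH}\|u_n\|_{\mathbb R}$. So there are at most $C2^{n(1-H)}\|u_n\|_{\mathbb R}$ nonzero terms, and
$$\|u_{n+1}-u_n\|_{\mathbb R}\le C2^{-n\kappa(\beta-H)}\|u_n\|_{\mathbb R}.$$

The product $\prod_n(1+C2^{-n\kappa(\beta-H)})$ converges. Hence the $u_n$ are uniformly bounded, and they converge to a function $u$ with
$$\|u-u_n\|_{\mathbb R}\le C2^{-n\kappa(\beta-H)}.$$
Since $g_n\to g$ uniformly, $u$ is the local time of $V+g$ on $I$.

If $|y-y'|\le2^{-n\beta}$, the same termwise bound and the same count give $|u_n(y)-u_n(y')|\le C2^{-n\kappa(\beta-H)}$. Thus $u$ is Hölder with exponent $\alpha=\kappa(1-H/\beta)$. Undoing the scaling proves (1).

The two bounds in (1) remain true when $\alpha$ is decreased. Taking $\alpha\le(1-H)/H$ gives
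$$|L_{[0,t]}(y)-L_{[0,t']}(y')|\le C\big(|t-t'|^{1-H}+|y-y'|^\alpha\big).\qquad∎$$

## 7. Proof of Theorem 2

The function $F$ is $H$-Hölder on $[0,1]$. By Theorem 1,
$$\big|\{t\in I:|F(t)-y|\le s\}\big|\le C|I|^{1-H}s\tag{18}$$
for all intervals $I\subset[0,1]$, all $y$ and all $s>0$.

**Parts 1 and 2.** Lift Lebesgue measure to the graph. By (18), a disc of radius $s$ has mass at most $Cs^{2-H}$. The mass distribution principle shows that the graph has positive $\mathcal H^{2-H}$ measure.

Consider a square $I\times I'$ of side $S$, with $I\subset[0,1]$, and fix $y\in I'$. Cut $I$ into equal intervals of length $s\le S$. If the graph meets the square above one of them, then $|F-y|\le C\max(S,s^H)$ on that interval. By (18), there are at most $CS^{1-H}\max(S,s^H)/s$ such intervals.

Above each of them, the part of the graph inside the square is covered by $C\min(S,s^H)/s$ squares of side $s$. The total number of squares is at most
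$$CS^{1-H}\cdot Ss^H/s^2=C(S/s)^{2-H}.$$
So the Assouad dimension is at most $2-H$, and the $\mathcal H^{2-H}$ measure is finite. The Assouad dimension is at least the Hausdorff dimension, which is $2-H$.

**Part 3.** By (18) with radius $Cs^H$, the set $F^{-1}(y)\cap I$ is covered by $C(|I|/s)^{1-H}$ intervals of length $s$, for every $s\le|I|$. Both assertions follow.

**Part 4.** Fix $y$. The function $t\mapsto L_{[0,t]}(y)$ is continuous and nondecreasing, and it is locally constant off $F^{-1}(y)$. Its Stieltjes measure is therefore carried by $F^{-1}(y)$, and it gives mass at most $C|I|^{1-H}$ to each interval $I$. Hence
$$\mathcal H^{1-H}(F^{-1}(y))\ge c\,L_{[0,1]}(y).$$

It remains to bound the dimension of the compact set $Z=\{y\in F([0,1]):L_{[0,1]}(y)=0\}$. Let $y=F(t)\in Z$, and let $I\subset[0,1]$ be any interval containing $t$. The function $L_I$ has integral $|I|$ and is supported within distance $C|I|^H$ of $y$. So its maximum is at least $c|I|^{1-H}$.

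By the Hölder bound in (1), $L_I$ is positive on an interval of length $c'|I|^H$. This interval lies within distance $C|I|^H$ of $y$, and it misses $Z$ because $L_{[0,1]}\ge L_I$. Thus $Z$ is uniformly porous, and a uniformly porous subset of $\mathbb R$ has Hausdorff dimension less than $1$. ∎
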